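# Finitely many physical measures and $C^r$-generic ergodicity for partially hyperbolic diffeomorphisms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider diffeomorphisms with a strong unstable bundle and make no assumption on the remaining directions. For every $1\le r\le\infty$, a $C^r$-dense set of them has finitely many physical measures, whose basins cover Lebesgue almost every point. This is the finiteness conjecture of Palis for this class. In the volume-preserving and symplectic categories, for every $2\le r\le\infty$, the $C^r$-generic such diffeomorphism is ergodic and mixing, and its strong unstable foliation is minimal.

## 1. Introduction

Let $M$ be a closed connected manifold of dimension $d$, with a smooth probability volume $m$. Fix $1\le u<d$. For $r\in\{1,2,\dots,\infty\}$, let $\mathrm{PH}^r$ be the open set of $C^r$ diffeomorphisms $f$ with a continuous invariant splitting $TM=E^u\oplus E^{cs}$, $\dim E^u=u$, such that for some Riemannian metric
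$$\|Df\,v\|>\max\{1,\|Df\,w\|\}\qquad\text{for all unit vectors } v\in E^u_x,\ w\in E^{cs}_x .$$
The bundle $E^u$ is tangent to an invariant foliation $W^u$. This foliation is *minimal* if every leaf is dense. We write $\mathrm{PH}^r_m$ and $\mathrm{PH}^r_\omega$ for the subsets preserving $m$ or a symplectic form $\omega$. In the second case $m$ is the normalized Liouville volume.

The *basin* $\mathcal B(\mu)$ of an invariant probability $\mu$ is the set of points whose forward empirical measures converge to $\mu$. The measure is *physical* if $m(\mathcal B(\mu))>0$. It is a *$u$-Gibbs state* if its conditional measures along $W^u$ are absolutely continuous.

### Previous results

**Physical measures.** Palis [Pa] conjectured that a $C^r$-dense set of systems has finitely many physical measures whose basins cover almost every point. For partially hyperbolic diffeomorphisms this conclusion can fail [CYZ]. It is known under hypotheses on the center:

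- mostly contracting or mostly expanding center [BV, ABV];
- a center that splits into one-dimensional bundles, with all $u$-Gibbs states hyperbolic [CM];
- a two-dimensional bunched center that is expanding on average, with an exponent gap [COSY].

Tsujii [Ts] proved it for generic partially hyperbolic surface endomorphisms. Tsujii and Zhang [TZ] proved it near time-one maps of generic conservative three-dimensional Anosov flows.

**Ergodicity.** Pugh and Shub [PS] conjectured that stable ergodicity is $C^r$-dense among conservative diffeomorphisms with a partially hyperbolic splitting $E^s\oplus E^c\oplus E^u$. This is known for $\dim E^c=1$ [HHU], and in the $C^1$ topology [ACW2]. Ergodicity is also $C^1$-generic in the symplectic case [ABW]. For $r\ge2$ and a higher-dimensional center, the available results require bunching or other structure; see [BW, LZ, Co]. To my knowledge, even the $C^2$-density of ergodicity was open.

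**Minimality and robust transitivity.** Crovisier and Potrie [CP] proved that conservative systems with $\dim E^c=1$ are $C^1$-generically robustly transitive and have minimal strong foliations. They ask about the $C^r$ topology. Núñez and Rodriguez Hertz [NH1] showed that, $C^1$-generically, a minimal expanding foliation is stably minimal if there is a periodic point of matching index.

### New results

**Theorem A.** *Let $1\le r\le\infty$. There is a dense subset of $\mathrm{PH}^r$, consisting of $C^\infty$ maps, each of which has only finitely many ergodic $u$-Gibbs states. These states have pairwise disjoint supports, each is physical, and their basins cover $m$-almost all of $M$.*

**Theorem B.** *Let $1\le r\le\infty$. For every $g$ in a dense $G_\delta$ subset of $\mathrm{PH}^r_m$, or of $\mathrm{PH}^r_\omega$, the foliation $W^u$ is minimal. If $r\ge2$, then in addition:*

1. *$g^n_*\sigma\to m$ for every absolutely continuous probability $\sigma$ on any unstable leaf;*
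2. *$m$ is the only $u$-Gibbs state, and $(g,m)$ is mixing, hence ergodic;*
3. *every measurable union of unstable leaves has volume $0$ or $1$.*

**Theorem C.** *Consider the volume-preserving $C^1$ diffeomorphisms with a partially hyperbolic splitting $E^s\oplus E^c\oplus E^u$, where $E^s,E^u\neq0$ and $\dim E^c$ is arbitrary. An open and dense subset of them consists of maps that are robustly transitive in $\mathrm{Diff}^1(M)$.*

Theorem B gives generic ergodicity; it does not give the stable ergodicity in the full Pugh–Shub conjecture. Theorem A does not address the stability assertions of Palis's program.

### The method

Like [NH1], we use a single expanding foliation, control *every* leaf, and pass from the leaves to the whole manifold, with no contracting bundle and no accessibility. In [NH1] the control comes from assumed minimality and from a superblender, which makes all leaves through an open set meet one stable set. Superblenders are obtained there by $C^1$ perturbations.

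Here the control comes from a statistical property that holds everywhere: any two nearby unstable plaques share most of their statistical future. This is a deterministic version of the asymptotic strong Feller property of Hairer and Mattingly [HM].

To obtain it, we compose $f$ with one fixed random diffeomorphism, made of tiny independent translations at all scales. An orbit meets a great many of these translations. Its endpoint, seen at finite resolution, cannot identify more than a few of them. Consequently, replacing the translation met at a typical time by fresh noise barely changes the distribution of the endpoint. So the fixed map inherits the smoothing effect of true noise. The proof uses resampling in the manner of Stein and Efron–Stein (see [BLM]).

## 2. Preliminaries

We write $\|\sigma\|$ for the total variation norm. Distinct ergodic probabilities are at distance $2$.

Fix $f\in\mathrm{PH}^2$, a smooth adapted metric [Go] making $E^u$ and $E^{cs}$ almost orthogonal, and a small $C^2$ neighborhood $\mathcal U$ of $f$. An *admissible manifold* is the image of an unstable leaf of a map in $\mathcal U$ under a finite, possibly empty, composition of maps in $\mathcal U$. The standard cone, curvature and distortion estimates [HPS; BDV, Ch. 11] give constants $C$ and $\lambda<1$ with the following properties.

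* **(P1)** Admissible manifolds are complete, injectively immersed and $C^2$. They are tangent to a narrow cone field around $E^u_f$, and their second fundamental forms are uniformly bounded. After rescaling the metric, their intrinsic balls of radius $10$ are graphs of small slope in exponential charts.
* **(P2)** If $L$ is admissible and $G$ is a composition of $t$ maps in $\mathcal U$, then $G^{-1}:G(L)\to L$ is $\lambda^t$-Lipschitz, and the logarithm of its Jacobian is $C$-Lipschitz.

For $x\in L$ and $0<\rho\le1$, the *plaque measure* with center $x$ and radius $\rho$ is the probability on $L$ with density proportional to $(\rho-\operatorname{dist}_L(x,\cdot))_+$. When $L=W^u_g(x)$ we denote it by $\nu^g_{x,\rho}$, or $\nu_{x,\rho}$. It is also defined for $C^1$ maps, and it is weakly continuous in $(x,g)\in M\times\mathrm{PH}^1$. Put
$$P_{n,\rho}\phi(x)=\int\phi\circ g^n\,d\nu_{x,\rho}.$$

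**Definition.** The map $g$ has *property (F)* if for all $\rho\in(0,1]$ and $\varepsilon>0$ there is $\kappa>0$ such that, for every $\phi\in C^0(M)$,
$$\limsup_{n\to\infty}\ \sup_{\operatorname{dist}(x,x')<\kappa}|P_{n,\rho}\phi(x)-P_{n,\rho}\phi(x')|\le\varepsilon\|\phi\|_\infty .$$

It is essential that $\kappa$ does not depend on $\phi$. Sections 3–5 prove the following.

**Theorem 2.1.** *Let $f\in\mathrm{PH}^2$. Every $C^\infty$ neighborhood of the identity contains a volume-preserving diffeomorphism $h$ such that $f\circ h$ has property (F). If $M$ is symplectic, $h$ can be taken symplectic.*

We begin with two lemmas on plaque measures.

**Lemma 2.2.** *Let $g\in\mathcal U$, $t\ge0$, $0<R\le\rho\le1$ and $\sigma=g^t_*\nu_{x,\rho}$. Then*
$$\Big\|\sigma-\int\nu_{y,R}\,d\sigma(y)\Big\|\le CR/\rho .$$

*Proof.* Let $K(y,\cdot)$ be the density of $\nu_{y,R}$. By (P1), its normalizing constant is $c_uR^{u+1}(1+O(R))$. Hence $\int K(y,z)\,dy=1+O(R)$.

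Let $F$ be the density of $\sigma$. Let $F^+$ be the density of the $g^t$-image of normalized volume on the leaf ball of radius $2\rho$ about $x$. By (P2), $F\le CF^+$, and $|F(y)-F(z)|\le C(R/\rho)F^+(z)$ whenever $K(y,z)\ne0$. Integrating gives the claim. ∎

For a large integer $j$, set
$$\delta=\delta_j=2^{-j},\qquad \theta=\frac1{2d},\qquad R=R_j=\delta^{1-\theta}.$$
Let $T$ be the least integer with $\lambda^T\le\delta$, so that $T\le Cj$. Constants $C,c>0$ never depend on $j$ or on the random parameters introduced below. A quantity is *negligible* if it is $O(e^{-cj})$.

**Lemma 2.3.** *Let $\nu$ be a plaque measure of radius $R$ on an admissible manifold $L$. Let $g_0,g_1,\ldots\in\mathcal U$, and write $y_t=g_{t-1}\cdots g_0(y)$. For large $j$:*

* **(a)** *$\nu\{\operatorname{dist}(y_t,z)\le10\delta\}\le C\delta^\theta$ for all $t\ge0$ and $z\in M$.*
* **(b)** *$\nu\{\operatorname{dist}(y_t,y_{t'})\le10\delta\}\le C\delta^\theta$ for all $t>t'\ge0$.*
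* **(c)** *If $A$ is a union of $b$ balls of radius $10\delta$, $t_1\ge T$, and $t_{i+1}-t_i\ge T$, then $\nu\{y_{t_1},\dots,y_{t_\ell}\in A\}\le(Cb\delta)^\ell$.*

*Proof.* Let $G=g_{t-1}\cdots g_0$ and $\rho\le1$. Suppose $A'\subset G(L)$ has volume at most $\beta\rho^u$ in each intrinsic $\rho$-ball. Then for $E\subset L$,
$$\operatorname{vol}(E\cap G^{-1}A')\le C\beta\operatorname{vol}(E^+),\tag{1}$$
where $E^+$ is the preimage of the intrinsic $\rho$-neighborhood of $G(E)$. To see this, take a maximal $\rho$-separated subset of $G(E)$. Its $\rho$-balls cover $G(E)$, its $\rho/2$-balls are disjoint, and $G^{-1}$ has bounded distortion on each ball.

The density of $\nu$ is at most $CR^{-u}$. An ambient ball of radius $12\delta$ meets an intrinsic unit ball in volume at most $C\delta^u$. So (a) follows from (1) with $\rho=R$, $E=\operatorname{supp}\nu$ and $\beta=C(\delta/R)^u$.

For (b), let $A'=\{y_t:\operatorname{dist}(y_t,y_{t'})\le10\delta\}$. Suppose two points of $A'$ lie in one intrinsic $R$-ball, at intrinsic distance $\tau$. Their preimages at time $t'$ are at distance at most $\lambda\tau$. Thus $(1-CR)\tau\le20\delta+\lambda\tau$, so $\tau\le C\delta$. Now apply (1) as in (a).

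For (c), apply (1) with $\rho=1$ at the times $t_\ell,t_{\ell-1},\dots,t_1$ in turn. Each application removes the last remaining condition and contributes a factor $Cb\delta^u\le Cb\delta$. It also enlarges the balls in the earlier conditions, and the initial plaque. By (P2), each radius grows in total by at most $\delta+\delta^2+\dots\le2\delta$. At the end we are left with a leaf ball of volume at most $CR^u$. ∎

## 3. The random perturbation

Set
$$a_j=2^{-j^2},\qquad s_j=a_{j+1}^2,\qquad I_j=\mathbb Z\cap[\,j^{12},(j+1)^{12}).$$
These are the amplitude, the resolution and the time window of level $j$.

Fix a finite atlas of charts in which $m$ is Lebesgue measure, or of Darboux charts in the symplectic case. Choose a maximal $\delta_j$-separated set $Z_j\subset M$, and a Borel partition $\{V_z\}_{z\in Z_j}$ with $V_z\subset B(z,\delta_j)$.

For $z\in Z_j$, choose vector fields $X_{j,z,1},\dots,X_{j,z,d}$ that are supported in $B(z,3\delta_j)$ and equal to the coordinate fields of a chart on $B(z,2\delta_j)$. We take them divergence-free, or Hamiltonian, with $C^i$ norms at most $C_i\delta_j^{-i}$. They are obtained by cutting off affine stream functions, or affine Hamiltonians, that vanish at $z$.

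Let $\xi_{j,z}\in\mathbb R^d$ be independent random vectors with a common smooth density $\varrho$ supported in the unit ball. Let $h_j$ be the time-one map of the field
$$a_j\sum_{z\in Z_j}\sum_{i=1}^d\xi_{j,z,i}\,X_{j,z,i}.$$
The supports have bounded overlap, so this field has $C^i$ norm at most $C_ia_j\delta_j^{-i}$. These bounds are summable in $j$ for each $i$. Therefore
$$h=h_{j_0}\circ h_{j_0+1}\circ\cdots$$
converges in $C^\infty$ to a volume-preserving, or symplectic, diffeomorphism. As $j_0\to\infty$, it tends to the identity uniformly in the parameters. Take $j_0$ large, so that $g=f\circ h\in\mathcal U$ for all parameters in the unit ball. We will show that $g$ has property (F) almost surely.

Write $g=G_1\circ h_j\circ G_2$, where $G_1,G_2$ do not depend on level $j$. Both $G_2$ and the flow defining $h_j$ move points by $O(a_j)\ll\delta_j$. This gives locality:

* **(L)** The point $g(y)$ depends on $\xi_{j,z}$ only if $\operatorname{dist}(y,z)<4\delta_j$.

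Let $S_j(y,\cdot)$ be the law of $g(y)$ when level $j$ is sampled afresh and the other levels are kept fixed. We let this Markov kernel act on measures.

**Lemma 3.1.** $\|S_j(y,\cdot)-S_j(y',\cdot)\|\le C\operatorname{dist}(y,y')/a_j$.

*Proof.* The map $G_1$ preserves total variation and $G_2$ is uniformly Lipschitz. So it suffices to compare the laws of $h_j(y)$ and $h_j(y')$, and we may assume $\operatorname{dist}(y,y')\le a_j$.

Choose $z$ with $y\in V_z$, and condition on the other parameters. In the chart, the field on $B(z,2\delta_j)$ is $Y+v$, where $v=a_j\xi_{j,z}$ is a constant vector and $Y$ extends to a $C^2$-small field on $\mathbb R^d$. The relevant flow lines stay in this ball.

The time-one map $w=\Psi(y,v)$ of $Y+v$ is $C^2$-close to $y+v$. We can therefore solve for $v=\Theta(y,w)$, and $\Theta$ has bounded first and second derivatives. The density of $w$ is
$$a_j^{-d}\,\varrho\big(\Theta(y,w)/a_j\big)\,|\det\partial_w\Theta(y,w)|.$$
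Its $y$-derivative is $O(a_j^{-d-1})$ and is supported on a set of volume $O(a_j^d)$. ∎

Choose a deterministic partition of unity $\{\psi_w\}_{w\in\mathcal Y_j}$ whose supports have diameter at most $s_j$, with
$$|\mathcal Y_j|\le Cs_j^{-d}\le2^{Cj^2},\qquad\sum_w|\psi_w(y)-\psi_w(y')|\le C\operatorname{dist}(y,y')/s_j .$$
Define the seminorm $|\sigma|_j=\sum_w|\sigma(\psi_w)|\le\|\sigma\|$. If $\sigma$ is a difference of two probabilities, then
$$\|S_j\sigma\|\le|\sigma|_{j-1}+Ca_j.\tag{2}$$
Indeed, for each $w\in\mathcal Y_{j-1}$, move the measure $\psi_w\sigma$ to one point of $\operatorname{supp}\psi_w$. The result has norm at most $|\sigma|_{j-1}$. By Lemma 3.1, this changes $S_j\sigma$ by at most $Cs_{j-1}/a_j=Ca_j$.

For $n\in I_{j+1}$ define
$$Q_{j,n}=\frac1{|I_j|}\sum_{k\in I_j}g_*^{\,n-k-1}\,S_j\,g_*^k .$$
This is the evolution for $n$ steps, with fresh noise used at one random time. The main estimate says that it is close to the true evolution.

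**Proposition 3.2.** *Almost surely, for all sufficiently large $j$,*
$$\big|g^n_*\nu_{x,R_j}-Q_{j,n}\nu_{x,R_j}\big|_j\le j^{-3}\qquad\text{for all }x\in M,\ n\in I_{j+1}.$$

*Proof of Theorem 2.1 from Proposition 3.2.* Fix $g$ satisfying the proposition, and fix $\rho$ and $\varepsilon$. By Lemma 2.2 and convexity, the same estimate holds for $\nu_{x,\rho}$ with the bound $j^{-2}$, for all large $j$ and uniformly in $x$.

Put $\sigma=\nu_{x,\rho}-\nu_{x',\rho}$ and $b_j=\max_{n\in I_{j+1}}|g^n_*\sigma|_j$. By (2), for large $j$,
$$b_j\le\max_{k\in I_j}\|S_jg^k_*\sigma\|+2j^{-2}\le b_{j-1}+3j^{-2}.$$
Choose $J$ so that this holds for $j>J$ and $\sum_{j>J}3j^{-2}<\varepsilon/2$. The function $b_J$ is continuous in $(x,x')$ and vanishes on the diagonal. So there is $\kappa>0$ such that $b_J<\varepsilon/2$ when $\operatorname{dist}(x,x')<\kappa$. For such pairs, $b_j\le\varepsilon$ for all $j\ge J$. Hence, for $n\in I_{j+1}$,
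$$|g_*^n\sigma(\phi)|\le\varepsilon\|\phi\|_\infty+2\sup_{\operatorname{dist}(y,y')\le s_j}|\phi(y)-\phi(y')| .$$
This is property (F). ∎

## 4. The resampling estimate

In this section and the next, fix a large $j$, a time $n\in I_{j+1}$, and the parameters of all levels other than $j$. Note that $n\le(j+2)^{12}$. Write $\xi=(\xi_z)_{z\in Z_j}$ for the parameters of level $j$, and $g_\xi$ for the resulting map. Put
$$D(\xi,\nu)=\big|(g_\xi^n)_*\nu-Q_{j,n}\nu\big|_j .$$
Unstable plaques themselves depend on $\xi$. To handle this later, we allow some parameters to be frozen.

**Lemma 4.1.** *Let $F\subset Z_j$ satisfy $|F|\le\delta^{-2/3}$. Fix arbitrary values in the unit ball for $\xi_z$, $z\in F$, and let the other coordinates be independent with density $\varrho$. Let $\nu$ be a fixed plaque measure of radius $R$ on an admissible manifold. Then*
$$\mathbb P\{D(\xi,\nu)>Cj^{-4}\}\le\exp(-\delta^{-\theta/2}).$$

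*Proof.* Take the following random objects, independent of each other and of $\xi$:

- a point $y$ with law $\nu$;
- a time $k$, uniform in $I_j$;
- a fresh sample $\xi'$ of all the coordinates of level $j$, including those in $F$.

Put $y_t=g_\xi^t(y)$. The *refreshed orbit* of $y$ uses $g_{\xi'}$ at time $k$ and $g_\xi$ at all other times. Its endpoint is
$$y^*=g_\xi^{\,n-k-1}\,g_{\xi'}\,g_\xi^k(y).$$
Define probability vectors on $\mathcal Y_j$ by
$$p_\xi(w)=\mathbb E[\psi_w(y_n)\mid\xi],\qquad q_\xi(w)=\mathbb E[\psi_w(y^*)\mid\xi].$$
Then $D(\xi,\nu)=\|p_\xi-q_\xi\|_1$.

**Step 1: influence of a block.** For $z\in Z_j$ let
$$J_z=Z_j\cap B(z,5\delta),\qquad B_z=B(z,9\delta).$$
By (L), the restriction of $g_\xi$ to $V_z$ depends only on the coordinates in $J_z$. Its restriction to $M\setminus B_z$ does not depend on them.

Given $\xi$, consider the probability that the true orbit visits $B_z$ before time $n$, and the same probability for the refreshed orbit. Let $\alpha_z(\xi)$ be their sum. If $\tilde\xi$ differs from $\xi$ only on $J_z$, then orbits avoiding $B_z$ are unchanged. Thus
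$$\|p_\xi-p_{\tilde\xi}\|_1+\|q_\xi-q_{\tilde\xi}\|_1\le2\alpha_z(\xi).\tag{3}$$
Bounded overlap of the balls $B_z$ and Lemma 2.3(a) give, for every $\xi$,
$$\sum_z\alpha_z(\xi)\le Cn,\qquad\max_z\alpha_z(\xi)\le Cn\delta^\theta.\tag{4}$$

**Step 2: a test function.** Let
$$\varphi_\xi=\frac{p_\xi-q_\xi}{p_\xi+q_\xi},\qquad\Phi_\xi=\sum_w\varphi_\xi(w)\psi_w,$$
with the convention $0/0=0$. Both are bounded by $1$ in absolute value. By Cauchy–Schwarz,
$$\tfrac12\,\mathbb E D^2\le\mathbb E\sum_w\varphi_\xi(w)\big(p_\xi(w)-q_\xi(w)\big)=\mathbb E\big[\Phi_\xi(y_n)-\Phi_\xi(y^*)\big].\tag{5}$$
We will also use the elementary inequality
$$|\varphi_\xi-\varphi_{\tilde\xi}|\le2\,\frac{|p_\xi-p_{\tilde\xi}|+|q_\xi-q_{\tilde\xi}|}{p_\xi}\qquad\text{wherever }p_\xi>0.\tag{6}$$

**Step 3: exchanging old and fresh parameters.** Call $z$ *free* if $J_z\cap F=\emptyset$. Let $\xi^z$ be obtained from $\xi$ by replacing the coordinates in $J_z$ with those of $\xi'$. Define the events
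$$E_z=\{y_k\in V_z,\ \text{and } y_t\notin B_z\text{ for }0\le t<k\},$$
$$H_z(\xi)=\{g_\xi^t(y)\in B_z\text{ for some }k<t<n\}.$$
The events $E_z$ are disjoint, and $E_z$ does not depend on the coordinates in $J_z$.

If no $E_z$ with $z$ free occurs, then $y_k$ is within $6\delta$ of $F$, or within $10\delta$ of an earlier $y_t$. By Lemma 2.3(b),(c), this has probability at most $C\delta^{1/3}+Cn\delta^\theta$, which is negligible. By Lemma 2.3(b), the sum $\sum_z\mathbb P(E_z\cap H_z(\xi))$ is also negligible.

For a free $z$, interchange the $J_z$-coordinates of $\xi$ and $\xi'$. This preserves the joint law and the event $E_z$, and it interchanges $\xi$ and $\xi^z$. In particular, $\sum_{z\text{ free}}\mathbb P(E_z\cap H_z(\xi^z))$ is negligible.

On $E_z\setminus H_z(\xi^z)$ we have $y^*=g^n_{\xi^z}(y)$. Indeed, along this orbit $g_{\xi^z}$ agrees with $g_{\xi'}$ at time $k$ and with $g_\xi$ at every other time. So, up to a negligible error, $\mathbb E\,\Phi_\xi(y^*)$ equals
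$$\sum_{z\text{ free}}\mathbb E\big[1_{E_z}\Phi_\xi(g^n_{\xi^z}y)\big]=\sum_{z\text{ free}}\mathbb E\big[1_{E_z}\Phi_{\xi^z}(y_n)\big],$$
where the equality is the same interchange. Substituting in (5), we obtain
$$\tfrac12\,\mathbb ED^2\le\sum_z\mathbb E\Big[1_{\{y_k\in V_z\}}\,\big|\Phi_\xi(y_n)-\Phi_{\xi^z}(y_n)\big|\Big]+O(e^{-cj}).\tag{7}$$

**Step 4: the endpoint identifies few blocks.** Fix $\xi$. All probabilities in this step are conditional on it. Define
$$\Delta_z(w)=\mathbb E_{\xi'}\big[\,|p_\xi(w)-p_{\xi^z}(w)|+|q_\xi(w)-q_{\xi^z}(w)|\,\big],$$
$$\mathcal I(w)=\{z:\Delta_z(w)>j^{-8}p_\xi(w)\},\qquad A(w)=\bigcup_{z\in\mathcal I(w)}V_z .$$
Given $y$, choose $\mathbf w\in\mathcal Y_j$ with probabilities $\psi_w(y_n)$, independently of $k$ and $\xi'$. Then $\mathbf w$ has law $p_\xi$, and $k$ is independent of $(y,\mathbf w)$. By (6), the conditional value of the sum in (7) is at most
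$$2j^{-8}+2\,\mathbb P\{y_k\in A(\mathbf w)\}.\tag{8}$$

By (3) and (4),
$$\sum_wp_\xi(w)\,|\mathcal I(w)|\le j^8\sum_{z,w}\Delta_z(w)\le Cnj^8 .$$
So, by Markov's inequality, $|\mathcal I(\mathbf w)|\le\delta^{-1/4}$ outside an event of negligible probability.

Now fix any $w$ with $|\mathcal I(w)|\le\delta^{-1/4}$. If an orbit visits $A(w)$ at more than $j^2T$ times in $I_j$, then $j^2$ of these times are $T$-separated. By Lemma 2.3(c), the set of such $y$ has $\nu$-measure at most
$$n^{j^2}(C\delta^{3/4})^{j^2}\le2^{-j^3/2}.$$
There are at most $2^{Cj^2}$ values of $w$. Hence the union of these exceptional sets has negligible measure.

It follows that, outside an event of negligible probability depending only on $(y,\mathbf w)$, the orbit of $y$ visits $A(\mathbf w)$ at most $j^2T$ times during $I_j$. Since $k$ is independent and uniform,
$$\mathbb P\{y_k\in A(\mathbf w)\}\le\frac{j^2T}{|I_j|}+O(e^{-cj})\le Cj^{-8}.$$
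Together with (7) and (8), this gives $\mathbb ED^2\le Cj^{-8}$. Therefore $\mathbb ED\le Cj^{-4}$.

**Step 5: concentration.** We use [BLM, Theorem 6.7]. Let $X$ be a function of independent variables, and let $X_i$ be its infimum over the $i$-th variable. If $\sum_i(X-X_i)^2\le v$ everywhere, then
$$\mathbb P\{X>\mathbb EX+t\}\le e^{-t^2/(2v)}.$$
By (3) and (4), this applies to $X=D$ with $v=Cn^2\delta^\theta$. Taking $t=j^{-4}$ proves the lemma. ∎

## 5. All unstable plaques at once

We now prove Proposition 3.2. Let $N=j^{13}$. Choose an $e^{-j^{14}}$-dense set $\mathcal X\subset M$ with at most $e^{Cj^{14}}$ points. Fix $x\in\mathcal X$.

**Exposing the past of $x$.** Put $x_t=g_\xi^{-t}(x)$ and
$$F(\xi)=Z_j\cap\bigcup_{t=1}^NB(x_t,10R).$$
Then
$$|F(\xi)|\le CN(R/\delta)^d=CN\delta^{-1/2}\le\delta^{-2/3}.$$

Suppose $\tilde\xi$ agrees with $\xi$ on $F(\xi)$. By (L),
$$g_{\tilde\xi}=g_\xi\quad\text{on }B(x_t,9R),\qquad1\le t\le N.\tag{9}$$
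So the two backward orbits of $x$ agree for $N$ steps, and $F(\tilde\xi)=F(\xi)$. Thus, for each set $F$, the event $\{F(\xi)=F\}$ depends only on the coordinates in $F$. Conditionally on $F(\xi)$ and on the coordinates in it, the remaining coordinates are still independent with density $\varrho$.

Now let $\tilde\xi$ equal $\xi$ on $F(\xi)$ and $0$ elsewhere. Write $g=g_\xi$, $\tilde g=g_{\tilde\xi}$ and $\tilde\nu=\nu^{\tilde g}_{x,R}$. The conditioning determines $\tilde\nu$, so Lemma 4.1 gives
$$\mathbb P\{D(\xi,\tilde\nu)>Cj^{-4}\}\le\exp(-\delta^{-\theta/2}).\tag{10}$$

**Claim.** *If $\operatorname{dist}(x,x')\le e^{-j^{14}}$, then $|D(\xi,\nu^g_{x',R})-D(\xi,\tilde\nu)|$ is negligible, uniformly in $\xi$, $x$ and $x'$.*

*Proof.* In the exponential chart at $x$, write the local leaves $W^u_g(x')$ and $W^u_{\tilde g}(x)$ as graphs over the $3R$-ball of $E^u_f(x)$, with values in $E^{cs}_f(x)$. Let $y$ and $\tilde y$ be points of the two graphs over the same base point.

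By (P2), both $g^{-t}y$ and $\tilde g^{-t}\tilde y$ lie in $B(x_t,5R)$ for $t\le N$. By (9), $\tilde g^{-t}\tilde y=g^{-t}\tilde y$ for these $t$.

Domination gives positive continuous functions $\beta,\gamma$ with $\beta/\gamma\le\lambda$, after increasing $\lambda<1$ if necessary. Near a point $z$, every map in $\mathcal U$ expands vectors in the unstable cone by at least $\gamma(z)$. It multiplies the length of vectors whose image lies in the center-stable cone by at most $\beta(z)$.

Contraction along the two leaves gives
$$\operatorname{dist}(g^{-N}y,g^{-N}\tilde y)\le8R\prod_{t=1}^N\gamma(x_t)^{-1}+e^{CN}\operatorname{dist}(x,x').$$
The chord from $y$ to $\tilde y$ lies in the center-stable cone. In the charts at the points $x_t$, the map $g^{-1}$ is $C^1$-close to a linear map preserving the splitting. So the chords between the backward iterates remain in that cone. Consequently,
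$$\operatorname{dist}(y,\tilde y)\le C\Big(\prod_{t=1}^N\beta(x_t)\Big)\operatorname{dist}(g^{-N}y,g^{-N}\tilde y)\le C\lambda^N .$$

The two graphs are uniformly $C^2$, and $C\lambda^N\ll R^2$. Hence their derivatives differ by $O(R)$ on the $2R$-ball. The projection $\pi:y\mapsto\tilde y$ therefore distorts leaf distances and volumes by a factor $1+O(R)$. It sends $x'$ to within $R^2$ of $x$. It follows that
$$\|\pi_*\nu^g_{x',R}-\tilde\nu\|\le CR .$$

The function $D(\xi,\cdot)$ is $2$-Lipschitz for total variation. Also, moving every point of the initial measure by at most $\tau$ changes $D$ by at most $e^{Cn}\tau/s_j$. The difference in the claim is thus at most $CR+e^{Cn}\lambda^N/s_j$. This is negligible, because $n\le(j+2)^{12}$ and $N=j^{13}$. ∎

Sum (10) over $x\in\mathcal X$ and $n\in I_{j+1}$. By the claim, the inequality of Proposition 3.2 fails at level $j$ with probability at most
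$$(j+2)^{12}\exp\big(Cj^{14}-2^{\theta j/2}\big).$$
This bound is uniform in the parameters of the other levels, so it holds unconditionally. It is summable in $j$. The Borel–Cantelli lemma proves Proposition 3.2, and with it Theorem 2.1. ∎

## 6. Proof of Theorem A

We use the following standard facts about $g\in\mathrm{PH}^2$; see [BDV, Ch. 11], and also [CYZ] for (G3).

* **(G1)** The foliation $W^u$ is absolutely continuous: in foliation boxes, the conditional measures of $m$ are equivalent to leaf volume.
* **(G2)** Ergodic components of $u$-Gibbs states are $u$-Gibbs states. If $\mu$ is an ergodic $u$-Gibbs state, then for $\mu$-almost every $x$, the basin $\mathcal B(\mu)$ has full volume in $W^u(x)$. We call such points *$\mu$-typical*.
* **(G3)** For $m$-almost every point, all limits of the forward empirical measures are $u$-Gibbs states.

Smooth maps are dense in $\mathrm{PH}^r$. By Theorem 2.1, it suffices to prove the conclusions for a map $g\in\mathrm{PH}^\infty$ with property (F). Take the constant $\kappa$ given by (F) for $\rho=1$ and $\varepsilon=1/3$.

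**Finiteness.** If $x$ is $\mu$-typical, the Cesàro averages of $g^n_*\nu_{x,1}$ converge to $\mu$. Typical points are dense in $\operatorname{supp}\mu$. Suppose the supports of two ergodic $u$-Gibbs states $\mu,\mu'$ are at distance less than $\kappa$. Then (F) gives $\|\mu-\mu'\|\le1/3$, so $\mu=\mu'$.

By compactness, there are finitely many ergodic $u$-Gibbs states $\mu_1,\dots,\mu_\ell$, and their supports $K_1,\dots,K_\ell$ are disjoint.

**The basins cover.** Let $U_i$ be the open $\kappa$-neighborhood of $K_i$. Fix $i$. Choose a continuous $\phi:M\to[0,1]$ equal to $1$ on $K_i$ and to $0$ on the other supports. Let $A_n=\frac1n\sum_{t<n}\phi\circ g^t$. Comparing with typical points, (F) gives
$$\liminf_n\int A_n\,d\nu_{x,1}\ge\tfrac23\quad(x\in U_i),\qquad\limsup_n\int A_n\,d\nu_{x,1}\le\tfrac13\quad(x\in U_{i'},\ i'\ne i).\tag{11}$$

Fix a leaf $L$ and a weak-$*$ limit point $\zeta$ of $(A_n)$ in $L^\infty(L)$. For $y\in L$ put
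$$\zeta_t(y)=\int\zeta\;d\big(g^{-t}_*\nu_{g^ty,1}\big).$$
For fixed $t$ we have $A_n\circ g^{-t}-A_n\to0$ uniformly. So (11) shows that $\zeta_t(y)\ge2/3$ when $g^ty\in U_i$, and that $\zeta_t(y)\le1/3$ when $g^ty\in U_{i'}$ with $i'\ne i$.

On the other hand, $\zeta_t(y)\to\zeta(y)$ for almost every $y\in L$. This is Lebesgue differentiation for the sets $C_t(y)=g^{-t}W^u_1(g^ty)$, where $W^u_\rho$ denotes a leaf ball of radius $\rho$. Indeed, if $t'\ge t$ and $C_{t'}(y')$ meets $C_t(y)$, then $C_{t'}(y')\subset g^{-t}W^u_3(g^ty)$. By (P2), the latter set has volume at most $C\operatorname{vol}C_t(y)$. The usual Vitali argument therefore gives the weak maximal inequality and the differentiation theorem. It applies to $\zeta_t$ because $g^{-t}_*\nu_{g^ty,1}$ is carried by $C_t(y)$, with density at most $C/\operatorname{vol}C_t(y)$.

Hence almost every point of every leaf visits at most one of the sets $U_i$ infinitely often. By (G1), so does $m$-almost every point. By (G2) and (G3), the empirical limits of almost every point are convex combinations of the $\mu_i$. A positive coefficient of $\mu_i$ forces infinitely many visits to $U_i$. So almost every point lies in one of the basins.

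**Each $\mu_i$ is physical.** By (G1), for $m$-almost every $x\in U_i$, the basins cover $\nu_{x,1}$-almost every point. Then (11) gives $\nu_{x,1}(\mathcal B(\mu_i))\ge2/3$. By (G1) again, $m(\mathcal B(\mu_i))>0$. ∎

## 7. Proof of Theorem B

**Lemma 7.1.** *If $g\in\mathrm{PH}^2_m$ has property (F), then for all $\rho\in(0,1]$ and $\phi\in C^0(M)$,*
$$\inf_n\Big\|P_{n,\rho}\phi-\int\phi\,dm\Big\|_\infty=0.\tag{12}$$

*Proof.* We first show that $g\times g$ is ergodic. For almost every $(x,y)$, the forward and backward empirical measures converge to the same ergodic measure $e(x,y)$. The backward limit is constant on $W^u(x)\times W^u(y)$. By (G1), there is therefore a set $\Gamma\subset M\times M$ of full measure such that, for $(x,y)\in\Gamma$, the Cesàro averages of $g^n_*\nu_{x,1}\otimes g^n_*\nu_{y,1}$ converge to $e(x,y)$.

The estimate in (F) holds uniformly on compact families of test functions, such as the sections of a continuous function on $M\times M$. Apply it with $\varepsilon=1/3$, changing one factor at a time. This gives
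$$\|e(x,y)-e(x',y')\|\le2/3$$
for pairs in $\Gamma$ whose corresponding coordinates are $\kappa$-close. The two ergodic measures are then equal. Since $\Gamma$ is dense and $M\times M$ is connected, $e$ is constant on $\Gamma$.

So $g$ is weakly mixing. Hence there is a sequence $n_i\to\infty$ along which $\phi\circ g^{n_i}\to\int\phi\,dm$ weak-$*$ in $L^\infty(m)$. By (F), the functions $P_{n,\rho}\phi$ are equicontinuous. Passing to a subsequence, $P_{n_i,\rho}\phi$ converges uniformly to a continuous function $\chi$.

For every open set $V$, the measure $\int_V\nu_{x,\rho}\,dm(x)$ is absolutely continuous, by (G1). Therefore $\int_V\chi\,dm=m(V)\int\phi\,dm$. Thus $\chi\equiv\int\phi\,dm$. ∎

Let $\mathcal R$ be the set of maps in $\mathrm{PH}^r_m$, or in $\mathrm{PH}^r_\omega$, that satisfy (12) for all rational $\rho\in(0,1]$ and all $\phi\in C^0(M)$. It suffices to test a countable dense set of functions $\phi$. The norm in (12) is continuous in $g$ for the $C^1$ topology. So $\mathcal R$ is a $G_\delta$ set.

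It is dense by Theorem 2.1 and Lemma 7.1. When $r=1$, we first approximate by a smooth volume-preserving map [Av], or by a smooth symplectic map [Ze].

Let $g\in\mathcal R$.

**Minimality.** Given a nonempty open set $V$, take a nonzero continuous $\phi\ge0$ supported in $V$. By (12), there is $n$ with $P_{n,1}\phi>0$ everywhere. Evaluating at $g^{-n}x$ shows that $W^u(x)$ meets $V$, for every $x$.

Now assume $r\ge2$.

**Statement 1.** By Lemma 2.2, for rational $\rho'\le\rho$ and all $n,t\ge0$,
$$\Big\|P_{n+t,\rho}\phi-\int\phi\,dm\Big\|_\infty\le\Big\|P_{n,\rho'}\phi-\int\phi\,dm\Big\|_\infty+C\frac{\rho'}{\rho}\|\phi\|_\infty .$$
Choose $\rho'$ small, and then choose $n$ by (12). This shows that $P_{t,\rho}\phi\to\int\phi\,dm$ uniformly as $t\to\infty$, for each $\rho$. An absolutely continuous probability $\sigma$ on a leaf is the total variation limit of $\int\nu_{y,\rho}\,d\sigma(y)$ as $\rho\to0$. Hence $g^n_*\sigma\to m$.

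**Statement 2.** By (G2) and statement 1, every ergodic $u$-Gibbs state equals $m$. By (G1), every probability $\sigma\ll m$ is an average of absolutely continuous probabilities on leaves. So $g^n_*\sigma\to m$, which gives mixing.

**Statement 3.** Use foliation boxes to fix a measurable partition $\mathcal P$ into pieces of leaves, with absolutely continuous conditional measures. For continuous $\phi$, statement 1 gives $\mathbb E_m(\phi\circ g^n\mid\mathcal P)\to\int\phi\,dm$ in $L^1$. If $E$ is a measurable union of leaves, then so is $g^{-n}E$. Therefore
$$\int_E\phi\,dm=\int_{g^{-n}E}\mathbb E_m(\phi\circ g^n\mid\mathcal P)\,dm\longrightarrow m(E)\int\phi\,dm .$$
Thus $1_E$ is almost everywhere constant. ∎

## 8. Robust consequences

Theorem B supplies the minimality that is a hypothesis in [NH1]. We can now apply the superblender argument of that paper. We use two facts about a $C^1$-generic $f\in\mathrm{PH}^1_m$.

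* The volume is ergodic and hyperbolic [ACW1]. There is a horseshoe $\Lambda$, with the same index as $m$, which is a stable superblender [ACW2, Corollary D; NH1, §3]. In particular, there is a disc in a leaf of $W^u_f$ such that every $C^1$-nearby disc meets $W^s(\Lambda_g)$, for every $g\in\mathrm{Diff}^1(M)$ near $f$. Here $\Lambda_g$ is the continuation of $\Lambda$.
* Hyperbolic periodic orbits of the same index are homoclinically related [AC].

**Proof of Theorem C.** Robust transitivity is an open condition, so it suffices to prove it for generic $f$. By Theorem B, applied to $f$ and to $f^{-1}$, both strong foliations of $f$ are minimal.

By minimality, compactness and the continuity of unstable plaques, there is $K>0$ with the following property. For all $g$ near $f$, every strong unstable ball of radius $K$ contains a disc close to the superblender disc, and hence meets $W^s(\Lambda_g)$. Pulling back by $g^n$ shows that $W^s(\Lambda_g)$ is dense in $M$. Consequently the stable manifold of a periodic orbit $O_g\subset\Lambda_g$ is dense.

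The same argument for $f^{-1}$ gives a periodic orbit $O'_g$ of the same index whose unstable manifold is dense. The two orbits are homoclinically related for $f$, and hence for all nearby $g$.

Given nonempty open sets $U$ and $V$, the set $U$ meets $W^s(O_g)$ and the set $V$ meets $W^u(O'_g)$. The inclination lemma gives $n>0$ with $g^n(U)\cap V\neq\emptyset$. ∎

Finally, we obtain Conjecture 1.4 of [NH1] and the three-dimensional case of its Conjecture 1.3.

**Corollary D.** *If $\dim M=3$, a generic $f\in\mathrm{Diff}^1_m(M)$ with positive metric entropy has a minimal expanding or contracting foliation, and is stably Bernoulli.*

*Proof.* By [ACW1], $f$ has a dominated splitting. One of its two bundles is one-dimensional. Since $f$ preserves volume, that bundle is uniformly expanded or contracted (see [NH1, §1]). Theorem B, applied to $f$ or $f^{-1}$, gives minimality. By the main theorem of [NH2], a generic $f\in\mathrm{Diff}^1_m(M^3)$ with a minimal expanding invariant foliation is stably Bernoulli. ∎

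## References

[AC] F. Abdenur, S. Crovisier, *Transitivity and topological mixing for $C^1$ diffeomorphisms*, in Essays in Mathematics and its Applications, Springer, 2012.

[ABV] J. Alves, C. Bonatti, M. Viana, *SRB measures for partially hyperbolic systems whose central direction is mostly expanding*, Invent. Math. 140 (2000).

[Av] A. Avila, *On the regularization of conservative maps*, Acta Math. 205 (2010).

[ABW] A. Avila, J. Bochi, A. Wilkinson, *Nonuniform center bunching and the genericity of ergodicity among $C^1$ partially hyperbolic symplectomorphisms*, Ann. Sci. Éc. Norm. Supér. 42 (2009).

[ACW1] A. Avila, S. Crovisier, A. Wilkinson, *Diffeomorphisms with positive metric entropy*, Publ. Math. IHÉS 124 (2016).

[ACW2] A. Avila, S. Crovisier, A. Wilkinson, *$C^1$ density of stable ergodicity*, Adv. Math. 379 (2021).

[BDV] C. Bonatti, L. Díaz, M. Viana, *Dynamics Beyond Uniform Hyperbolicity*, Springer, 2005.

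[BV] C. Bonatti, M. Viana, *SRB measures for partially hyperbolic systems whose central direction is mostly contracting*, Israel J. Math. 115 (2000).

[BLM] S. Boucheron, G. Lugosi, P. Massart, *Concentration Inequalities*, Oxford University Press, 2013.

[BW] K. Burns, A. Wilkinson, *On the ergodicity of partially hyperbolic systems*, Ann. of Math. 171 (2010).

[CM] Y. Cao, Z. Mi, *Finiteness of physical measures for diffeomorphisms with multi 1-D centers*, arXiv:2306.06575.

[COSY] P. Carrasco, D. Obata, R. Saghin, J. Yang, *Expanding on average diffeomorphisms*, arXiv:2610.25559.

[Co] B. Cooper, *Stable ergodicity of expanding on average partially hyperbolic diffeomorphisms with two-dimensional center*, arXiv:2610.24946.

[CP] S. Crovisier, R. Potrie, *Robust transitivity versus trapping regions for partially hyperbolic diffeomorphisms*, arXiv:2607.04496.

[CYZ] S. Crovisier, D. Yang, J. Zhang, *Empirical measures of partially hyperbolic attractors*, Comm. Math. Phys. 375 (2020).

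[Go] N. Gourmelon, *Adapted metrics for dominated splittings*, Ergodic Theory Dynam. Systems 27 (2007).

[HM] M. Hairer, J. Mattingly, *Ergodicity of the 2D Navier–Stokes equations with degenerate stochastic forcing*, Ann. of Math. 164 (2006).

[HPS] M. Hirsch, C. Pugh, M. Shub, *Invariant Manifolds*, Lecture Notes in Math. 583, 1977.

[HHU] F. Rodriguez Hertz, M. A. Rodriguez Hertz, R. Ures, *Accessibility and stable ergodicity for partially hyperbolic diffeomorphisms with 1D-center bundle*, Invent. Math. 172 (2008).

[LZ] M. Leguil, Z. Zhang, *$C^r$-prevalence of stable ergodicity for a class of partially hyperbolic systems*, J. Eur. Math. Soc. 24 (2022).

[NH1] G. Núñez, J. Rodriguez Hertz, *Stable minimality of expanding foliations*, arXiv:1908.09079.

[NH2] G. Núñez, J. Rodriguez Hertz, *Minimality and stable Bernoulliness in dimension 3*, arXiv:1905.04414.

[Pa] J. Palis, *A global view of dynamics and a conjecture on the denseness of finitude of attractors*, Astérisque 261 (2000).

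[PS] C. Pugh, M. Shub, *Stably ergodic dynamical systems and partial hyperbolicity*, J. Complexity 13 (1997).

[Ts] M. Tsujii, *Physical measures for partially hyperbolic surface endomorphisms*, Acta Math. 194 (2005).

[TZ] M. Tsujii, Z. Zhang, *Perturbation of the time-1 map of a generic volume-preserving 3-dimensional Anosov flow*, arXiv:2604.18891.

[Ze] E. Zehnder, *Note on smoothing symplectic and volume-preserving diffeomorphisms*, Lecture Notes in Math. 597, 1977.
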